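\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sdiff}{\mathbin{\triangle}}
\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1}: }

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Anisotropic Mullins--Sekerka flow]{Existence of weak solutions for the
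Mullins--Sekerka flow with anisotropic Gibbs--Thomson law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Mullins--Sekerka flow for an arbitrary smooth, uniformly
elliptic surface energy. We prove that weak solutions exist for all times and in
every dimension, without assuming that the energies of the approximations
converge. At almost every time the phase interface is $C^2$-rectifiable, and its
anisotropic mean curvature equals the chemical potential almost everywhere. The
main step is a stability theorem for the Gibbs--Thomson law whose proof uses no
monotonicity formula. It also yields the lower semicontinuity of anisotropic
Willmore energies along converging boundaries.
\end{abstract}

\maketitle

\section{Introduction}

We consider two phases of a material in a bounded smooth domain
$\Omega\subset\R^d$ or in $\Omega=\mathbb{T}^d$, $d\geq2$. One phase occupies
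the set $E(t)$, and the interface $\Gamma(t)=\Omega\cap\partial E(t)$ moves by
diffusion through the bulk. In crystalline materials the energy of the interface
depends on its orientation. It is then given by
\[
  P_\Phi(E;\Omega)=\int_{\Omega\cap\partial^*E}\Phi(\nu_E)\,d\Ha^{d-1},
\]
where $\nu_E$ is the outer unit normal. Throughout,
$\Phi\in C^\infty(\R^d\setminus\{0\})$ is positive, positively one-homogeneous,
and elliptic:
\begin{equation}\label{eq:Phi}
  D^2\Phi(\nu)\tau\cdot\tau>0\qquad\text{for }|\nu|=|\tau|=1,\ \tau\perp\nu .
\end{equation}
We do not require $\Phi$ to be even or close to the Euclidean norm.

Let $\nu$ be the outer normal of $E(t)$, let $V$ be the normal velocity, and let
$[\cdot]$ be the outer minus the inner trace on $\Gamma(t)$. The anisotropic
mean curvature is $H=\dive_{\Gamma(t)}D\Phi(\nu)$. With the chemical potential
$u$ the flow reads
\begin{alignat}{2}
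  \Delta u&=0&\quad&\text{in }\Omega\setminus\Gamma(t),\label{eq:1}\\
  V&=[\nu\cdot\nabla u]&&\text{on }\Gamma(t),\label{eq:2}\\
  u&=H&&\text{on }\Gamma(t),\label{eq:3}\\
  \nu_\Omega\cdot\nabla u&=0&&\text{on }\partial\Omega,\label{eq:4}\\
  \nu_\Omega\cdot D\Phi(\nu)&=0&&\text{on }\partial\Omega\cap\ol{\Gamma(t)},
  \label{eq:5}\\
  E(0)&=E_0.\label{eq:6}
\end{alignat}
Here \eqref{eq:1}, \eqref{eq:2}, \eqref{eq:4} express the balance of mass,
\eqref{eq:3} is the Gibbs--Thomson law, and \eqref{eq:5} is the natural contact
condition. Smooth solutions preserve $|E(t)|$ and satisfy
\begin{equation}\label{eq:energy}
  \frac{d}{dt}P_\Phi(E(t);\Omega)=-\int_\Omega|\nabla u|^2\,dx .
\end{equation}
Components of $E(t)$ may disappear or merge, so a long-time theory has to deal
with weak solutions.

For $\Phi=|\cdot|$, Luckhaus and Sturzenhecker \cite{LS} constructed such
solutions by an implicit time discretization. They had to assume that no surface
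area is lost in the limit. R\"oger \cite{R05} removed this assumption in three
dimensions. He used Sch\"atzle's compactness theorem \cite{S01} for boundaries
whose mean curvature is the trace of a function in $W^{1,p}$, $p>d/2$, and the
generalized mean curvature of \cite{R04}. Abels and R\"oger \cite{AR} treated the
coupling with the Navier--Stokes equations. Hensel and Stinson \cite{HS} obtained
contact angles and a sharp dissipation inequality for $d=2,3$.

All these unconditional results depend on the monotonicity formula, which is a
special feature of the area integrand \cite{All}. For anisotropic energies,
Garcke and Schaubeck \cite{GS} and Kraus \cite{Kra} solved the Stefan problem
with positive heat capacity. There a minimality property that goes back to
Luckhaus \cite{Luc} prevents a loss of energy. For vanishing heat capacity, which
is the case considered here, the result of \cite{Kra} is conditional. To our
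knowledge, the unconditional existence of solutions that satisfy \eqref{eq:3} on
the phase interface has been open for general $\Phi$, already for $d=3$.

Our main result settles this question in all dimensions. A set $E$ is said to
have a \emph{generalized mean curvature} $H_E$ if countably many
$C^2$-hypersurfaces cover almost all of $\partial^*E$. In that case $H_E$ is the
anisotropic mean curvature of these hypersurfaces, see
Definition~\ref{def:curv}.

\begin{theorem}\label{thm:main}
Let $d\geq2$, let $\Omega$ and $\Phi$ be as above, and let $E_0\subset\Omega$
have finite perimeter and $0<|E_0|<|\Omega|$. Then there are sets $E(t)$ with
$E(0)=E_0$, $|E(t)|=|E_0|$, and characteristic function
$\chi\in C([0,\infty);L^1(\Omega))\cap L^\infty(0,\infty;BV(\Omega))$, and there
is $u\in L^2_\loc([0,\infty);H^1(\Omega))$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item For all $\zeta\in C^\infty_c(\ol\Omega\times[0,\infty))$,
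\begin{equation}\label{eq:diff}
  \int_0^\infty\!\!\int_\Omega
  \big(\chi\,\partial_t\zeta-\nabla u\cdot\nabla\zeta\big)\,dx\,dt
  +\int_{E_0}\zeta(x,0)\,dx=0 .
\end{equation}
\item For almost every $t$ the set $E(t)$ has a generalized mean curvature, and
\begin{equation}\label{eq:GT}
  H_{E(t)}=u(\cdot,t)\qquad\Ha^{d-1}\text{-almost everywhere on }
  \Omega\cap\partial^*E(t).
\end{equation}
\item There is a measurable family of finite measures $\cV_t$ on
$\ol\Omega\times S^{d-1}$ such that, for almost every $t$ and all
$\eta\in C^1(\ol\Omega;\R^d)$ tangential to $\partial\Omega$,
\begin{gather}
  \int\eta\cdot\nu\,d\cV_t=\int_{E(t)}\dive\eta\,dx,\label{eq:var1}\\
  \int\big(\Phi(\nu)\dive\eta-\nu\cdot D\eta\,D\Phi(\nu)\big)\,d\cV_t
  =\int_{E(t)}\dive(u\eta)\,dx,\label{eq:var2}\\
  P_\Phi(E(t);\Omega)\leq\int\Phi(\nu)\,d\cV_t\leq P_\Phi(E_0;\Omega)
  -\frac12\int_0^t\!\!\int_\Omega|\nabla u|^2\,dx\,ds.\label{eq:var3}
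\end{gather}
\item If $d\leq3$, then for almost every $t$ the set $E(t)$ has an open
representative with
$\Ha^{d-1}(\Omega\cap\partial E(t))\leq C(d,\Phi)P_\Phi(E_0;\Omega)$.
\end{enumerate}
Every limit point of the time-discrete solutions of Section~\ref{sec:td} has
these properties.
\end{theorem}

The difficult assertion is (ii). It follows from a result that does not involve
time. We state it for \emph{Gibbs--Thomson pairs} $(E,u)$, which are introduced
in Definition~\ref{def:pair}. They include the time-discrete solutions. They also
include every set $E$ with $C^2$-boundary, together with a continuous
$u\in W^{1,1}$ such that $H_E=u$ on $\partial E$.

\begin{theorem}\label{thm:stab}
Let $U\subset\R^d$ be open and let $(E_j,u_j)$ be Gibbs--Thomson pairs in $U$
with
\[
  \sup_j\big(P_\Phi(E_j;U)+\|u_j\|_{W^{1,1}(U)}\big)<\infty,\qquad
  \chi_{E_j}\to\chi_E\ \text{ in }L^1_\loc(U).
\]
Then $E$ has a generalized mean curvature, and the following holds.
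\begin{enumerate}[\upshape(a)]
\item If $u_j\wto u$ weakly in $W^{1,1}(U)$, then $H_E=u$ holds
$\Ha^{d-1}$-almost everywhere on $U\cap\partial^*E$.
\item For every $1\leq q<\infty$,
\[
  \int_{U\cap\partial^*E}|H_E|^q\,d\Ha^{d-1}\leq
  \liminf_{j\to\infty}\int_{U\cap\partial^*E_j}|u_j|^q\,d\Ha^{d-1}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:lsc}
Let $1\leq q<\infty$ and let $E_j\subset\R^d$ be bounded open sets with
$C^2$-boundary such that $\int_{\partial E_j}(1+|H_{E_j}|^q)\,d\Ha^{d-1}$ is
bounded and $\chi_{E_j}\to\chi_E$ in $L^1_\loc$. Then $E$ has a generalized mean
curvature and
\[
  \int_{\partial^*E}|H_E|^q\,d\Ha^{d-1}\leq
  \liminf_{j\to\infty}\int_{\partial E_j}|H_{E_j}|^q\,d\Ha^{d-1}.
\]
\end{corollary}

\begin{remark}
Equation \eqref{eq:diff} encodes \eqref{eq:1}, \eqref{eq:2}, \eqref{eq:4}, and
\eqref{eq:6}. Equation \eqref{eq:var2} is a varifold form of \eqref{eq:3} and
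\eqref{eq:5} in the spirit of Chen \cite{Chen}, and it follows from weak
compactness alone. It does not imply \eqref{eq:GT}. For example, if $\Phi$ is
even and $\cV_t$ covers a smooth interface three times, then \eqref{eq:var2}
says that $3H=u$. By \eqref{eq:GT}, on the other hand, the classical law holds
wherever the interface is of class $C^2$.

We do not claim that the energies converge or that $\cV_t$ has integer
multiplicity. Also, \eqref{eq:var3} contains only half of the dissipation in
\eqref{eq:energy}.
\end{remark}

\begin{remark}
In Theorem~\ref{thm:stab}(a) a bound in $W^{1,1}$ together with
$L^1$-convergence would not suffice. Indeed, let $E_j=E$ be a Wulff shape, which
has constant curvature $H>0$, and let $u_j=H\,(1-j\dist(\cdot,\partial E))_+$.

For the area integrand, $C^2$-rectifiability and lower semicontinuity results of
the above type are due to Sch\"atzle \cite{S09} and Menne \cite{Men}. For
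anisotropic integrands, first order rectifiability of varifolds was proved in
\cite{DDG}. Kolasi\'nski and Santilli \cite{KS} obtained $C^2$-rectifiability for
bounded anisotropic mean curvature, under an absolute continuity assumption on
the support. Anisotropic Michael--Simon inequalities are studied in \cite{DP};
see \cite{DeR} for an account of the field. We use none of these results.
\end{remark}

\begin{remark}
The strategy for Theorem~\ref{thm:main} is the one of Abels and R\"oger
\cite[Section~4]{AR}, see also \cite{R04,R05}. At almost every time the
potentials are bounded in $H^1$ along a subsequence, which depends on that time.
The dependence is harmless because the limiting curvature is determined by $E(t)$
alone. A truncation then identifies this curvature with the weak space-time limit
of the potentials.

What has to be replaced is the varifold theory. From \cite{S01} we keep the idea
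that the uppermost and the lowermost sheet of the approximating interfaces give
one inequality each. Two further steps take the place of monotonicity. First, we
obtain a lower area bound by estimating projections of the interface in Hausdorff
content. Second, we replace the uppermost sheet by an almost minimal boundary that
satisfies the desired curvature inequality and agrees with that sheet on a set of
positive measure. Both steps use that the flux in the equation for graphs is
bounded, as in the removability theorem of De Giorgi and Stampacchia \cite{DGS}.
The replacement comes from an $L^1$-penalization, related to the construction of
variational mean curvatures in \cite{BGT}.
\end{remark}

Section~\ref{sec:not} fixes the notation and states the results that we quote.
The time-discrete solutions are constructed in Section~\ref{sec:td}.
Theorem~\ref{thm:stab} and Corollary~\ref{cor:lsc} are proved in
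Section~\ref{sec:stab}, and Theorem~\ref{thm:main} in Section~\ref{sec:limit}.

\section{Notation and Preliminaries}\label{sec:not}

We put $n=d-1$. Open balls in $\R^d$ and $\R^n$ are denoted by $B_r(x)$ and
$D_r(y)$, and the center is omitted if it is the origin. Unless stated otherwise,
$c$ and $C$ are positive constants that depend only on $d$ and $\Phi$.

By \eqref{eq:Phi} the function $\Phi$ is convex. Hence
$D\Phi(p)\cdot\nu\leq\Phi(\nu)$ for all $p\neq0$, with equality if $p$ is a
positive multiple of $\nu$. In orthonormal coordinates $x=(y,z)\in\R^n\times\R$
we set $\Psi(\xi)=\Phi(-\xi,1)$. Then $D^2\Psi$ is bounded and positive definite,
and
\begin{equation}\label{eq:Psi}
  |D\Psi(\xi)|\leq C,\qquad\Psi(\xi)\geq c|\xi|,\qquad
  D\Psi(\xi)\cdot\xi\geq c|\xi|-C,
\end{equation}
uniformly in the choice of coordinates. The subgraph of a function $w$ has the
anisotropic mean curvature
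\[
  H[w]:=-D^2\Psi(\nabla w):D^2w .
\]
For $w\in C^2$ this equals $-\dive D\Psi(\nabla w)$, which is the divergence of
the field $(y,z)\mapsto D\Phi(-\nabla w(y),1)$.

\subsection{Measures and BV-functions}
We refer to \cite{AFP,EG} for sets of finite perimeter. Reduced boundaries are
always taken in the open set under consideration. If $\rho$ is a Radon measure and
$\Gamma$ a Borel set, then for $\Ha^n$-almost every $x\in\Gamma$
\begin{equation}\label{eq:dens}
  \rho(B_r(x))=O(r^n),\qquad\rho(B_r(x)\setminus\Gamma)=o(r^n)
  \qquad\text{as }r\to0,
\end{equation}
see \cite[Theorem~2.56]{AFP}. If $u\in BV_\loc$, then
$\int_{B_r(x)}|u|=O(r^d)$ for $\Ha^n$-almost every $x$. If $u\in W^{1,1}_\loc$,
then $\Ha^n$-almost every point is a Lebesgue point \cite[Section~5.9]{EG}.
Pointwise values of Sobolev functions are understood in this sense. A sequence
that converges in $H^1$ has a subsequence that converges outside a set of zero
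capacity, and thus $\Ha^n$-almost everywhere.

\begin{definition}\label{def:curv}
A set $E$ of locally finite perimeter has a \emph{generalized mean curvature} if
there are $C^2$-hypersurfaces $M_1,M_2,\dots$ that cover $\Ha^n$-almost all of
$\partial^*E$. For almost every $x\in M_i\cap\partial^*E$ we then define
$H_E(x)=\dive_{M_i}D\Phi(\nu_i)(x)$, where $\nu_i$ is the local unit normal field
of $M_i$ with $\nu_i(x)=\nu_E(x)$.
\end{definition}

Two $C^2$-hypersurfaces have the same tangent plane and second fundamental form at
almost all common points. Therefore $H_E$ depends only on $E$. We also recall that
a function in $W^{2,2}_\loc$ agrees, together with its first and second
derivatives, with a $C^2$-function outside a set of arbitrarily small measure
\cite{CZ}.

\subsection{Hausdorff content}
Let $\Ha^s_\infty(A)$ be the infimum of $\sum_ir_i^s$ over all covers of $A$ by
open balls of radii $r_i$. In particular, $\Ha^0_\infty(A)<1$ means that $A$ is
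empty. The boxing inequality \cite{Gus} and the coarea formula give
\begin{equation}\label{eq:box}
  \Ha^{n-1}_\infty(\{v\geq1\})\leq C\int_{\R^n}|\nabla v|\,dy
\end{equation}
for Lipschitz functions $v$ on $\R^n$ with compact support. The next lemma is the
usual energy argument for projections, cf.\ \cite[Chapter~9]{Mat}.

\begin{lemma}\label{lem:proj}
Let $n\geq2$ and let $A\subset\R^d$ be compact. Then there is an orthogonal
projection $\pi$ onto a hyperplane with
$\Ha^n_\infty(A)\leq C\,\Ha^{n-1}_\infty(\pi A)^{n/(n-1)}$.
\end{lemma}

\begin{proof}
We may assume $\Ha^n_\infty(A)>0$. By Frostman's lemma \cite[Theorem~8.8]{Mat}
there is a measure $\rho$ on $A$ with $\rho(B_r(x))\leq r^n$ for all balls and
with mass $m\geq c\,\Ha^n_\infty(A)$. For every $x$,
\[
  \int|x-x'|^{1-n}\,d\rho(x')\leq(n-1)\int_0^\infty\min(r^n,m)\,r^{-n}\,dr
  =Cm^{1/n}.
\]
The mean value of $|\pi x|^{1-n}$ over all $\pi$ is $C|x|^{1-n}$. Hence some $\pi$
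satisfies $\iint|\pi x-\pi x'|^{1-n}\,d\rho\,d\rho\leq Cm^{1+1/n}$. Given a cover
of $\pi A$ by balls of radii $r_i$, we pass to disjoint subsets of these balls
that still cover $\pi A$, and call their $\pi_\#\rho$-measures $m_i$. Then
\[
  m^2\leq\sum_im_i^2r_i^{1-n}\,\sum_ir_i^{n-1}\leq Cm^{1+1/n}\sum_ir_i^{n-1}.
  \qedhere
\]
\end{proof}

\subsection{Almost minimal sets}
A set $E$ of locally finite perimeter is \emph{almost minimal} in $U$ if every
point of $U$ is the center of a ball $B$ such that, for some $\Lambda$,
\[
  P_\Phi(E;B)\leq P_\Phi(F;B)+\Lambda|E\sdiff F|\qquad
  \text{whenever }E\sdiff F\Subset B .
\]
We need the following classical facts \cite{Bom,DS}; see \cite{DM} for the
formulation in terms of sets.

\begin{theorem}\label{thm:reg}
Let $E$ be almost minimal in $U$ and let $K=U\cap\spt|\nabla\chi_E|$. Then
$\Ha^n(K\setminus\partial^*E)=0$. At every point of $K$ both $E$ and its
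complement have lower Lebesgue density at least $c$. Outside a relatively closed
$\Ha^n$-null set, $K$ is a $C^1$-hypersurface.
\end{theorem}

We always represent such a set by a union of components of $U\setminus K$. Thus
$E$ is open and $E\cup K$ is relatively closed.

\begin{definition}\label{def:pair}
Let $E$ have locally finite perimeter in $U$ and let
$u\in C(U)\cap W^{1,1}_\loc(U)$. We call $(E,u)$ a \emph{Gibbs--Thomson pair} if
for every $x\in U$ and $\eps>0$ there is a ball $B=B_r(x)\Subset U$ such that
\[
  P_\Phi(E;B)-\int_{E\cap B}u\,dx\leq P_\Phi(F;B)-\int_{F\cap B}u\,dx
  +\eps|E\sdiff F|\qquad\text{whenever }E\sdiff F\Subset B .
\]
\end{definition}

No lower bound on $r$ is required. Clearly $E$ is then almost minimal. If $(E,u)$
is a Gibbs--Thomson pair, so is the rescaled pair $(E/r,\,r\,u(r\,\cdot))$.
Moreover, $(U\setminus E,-u)$ is a Gibbs--Thomson pair for the integrand
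$\Phi(-\,\cdot)$, and for this integrand the curvature of $U\setminus E$ is $-H_E$.
We refer to this as \emph{passing to complements}.

Suppose that $\partial E$ is of class $C^2$ and that
$u\in C(U)\cap W^{1,1}_\loc(U)$ equals $H_E$ on $\partial E$. Then $(E,u)$ is a
Gibbs--Thomson pair. For $x\notin\partial E$ this follows from the isoperimetric
inequality. For $x\in\partial E$ let $Z=D\Phi(\nabla\mathrm{sd})$, where
$\mathrm{sd}$ is the signed distance from $\partial E$. Then
$P_\Phi(F;B)-P_\Phi(E;B)\geq\int(\chi_F-\chi_E)\dive Z$, and $\dive Z$ is
continuous with value $u(x)$ at $x$.

\section{Time-discrete approximation}\label{sec:td}

We use the scheme of \cite{LS}. For $f$ with mean value zero let
$\|f\|_{-1}=\|\nabla(-\Delta_N)^{-1}f\|_{L^2(\Omega)}$, where $\Delta_N$ is the
Neumann Laplacian on functions with mean value zero. Given $h>0$, we put
$E^h(t)=E_0$ for $t\leq0$. On each interval $(\ell h,(\ell+1)h]$,
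$\ell=0,1,\dots$, we let $E^h(t)$ be one fixed minimizer of
\begin{equation}\label{eq:scheme}
  F\mapsto P_\Phi(F;\Omega)+\frac1{2h}\|\chi_F-\chi^h(t-h)\|_{-1}^2,
  \qquad|F|=|E_0|,
\end{equation}
where $\chi^h(t)=\chi_{E^h(t)}$. Minimizers exist by the direct method. The
purpose of this section is to prove the following statement.

\begin{proposition}\label{prop:td}
There are functions $u^h(t)\in C^1(\ol\Omega)$, constant in $t$ on the same
intervals, such that for all $t>0$ the pair $(E^h(t),u^h(t))$ is a Gibbs--Thomson
pair in $\Omega$ and
\begin{gather}
  \int_\Omega\frac{\chi^h(t)-\chi^h(t-h)}h\,\zeta\,dx
  =-\int_\Omega\nabla u^h(t)\cdot\nabla\zeta\,dx,\label{eq:td1}\\
  \int_{\partial^*E^h(t)}\big(\Phi(\nu)\dive\eta-\nu\cdot D\eta\,D\Phi(\nu)\big)
  \,d\Ha^n=\int_{E^h(t)}\dive(u^h(t)\eta)\,dx\label{eq:td2}
\end{gather}
for all $\zeta\in H^1(\Omega)$ and all tangential $\eta\in C^1(\ol\Omega;\R^d)$.
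Furthermore,
\begin{gather}
  P_\Phi(E^h(t);\Omega)+\frac12\int_0^t\|\nabla u^h\|_{L^2(\Omega)}^2\,ds
  \leq P_\Phi(E_0;\Omega),\label{eq:td3}\\
  \|u^h(t)\|_{H^1(\Omega)}\leq
  C(\Omega,\Phi,E_0)\big(1+\|\nabla u^h(t)\|_{L^2(\Omega)}\big).\label{eq:td4}
\end{gather}
\end{proposition}

\begin{proof}
Fix $t$ and write $E=E^h(t)$.
\step1
Let $u_0=-\frac1h(-\Delta_N)^{-1}(\chi^h(t)-\chi^h(t-h))$. This function belongs
to $C^1(\ol\Omega)$ by elliptic regularity. For any constant $\lambda$, the choice
$u^h(t)=u_0+\lambda$ satisfies \eqref{eq:td1}. Comparing $E$ with $E^h(t-h)$ in
\eqref{eq:scheme} and summing over the time steps gives \eqref{eq:td3}. We expand
the square in \eqref{eq:scheme} around $\chi_E$ and use the embedding of
$L^{2d/(d+1)}(\Omega)$ into $H^1(\Omega)^*$. For $|F|=|E|$ this yields
\begin{equation}\label{eq:min}
  P_\Phi(E;\Omega)-\int_Eu_0\,dx\leq P_\Phi(F;\Omega)-\int_Fu_0\,dx
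  +\frac{C(\Omega)}h|E\sdiff F|^{1+1/d}.
\end{equation}

\step2
Since $\chi_E$ is not constant, there is $\xi\in C_c^\infty(\Omega;\R^d)$ with
$\int_E\dive\xi>1$. Given a tangential field $\eta$, we move $E$ by the flow of
$\eta$ for a time $s$. By the implicit function theorem we can then restore the
volume with the flow of $\xi$. The resulting sets $F_s$ satisfy
$|E\sdiff F_s|=O(s)$, so the last term in \eqref{eq:min} is $o(s)$. Let
$L(\eta)$ be the left-hand side of \eqref{eq:td2} minus $\int_E\dive(u_0\eta)$.
Differentiation at $s=0$ gives
\[
  L(\eta)=\lambda\int_E\dive\eta\,dx,\qquad
  \lambda:=L(\xi)\Big/\int_E\dive\xi\,dx .
\]
This is \eqref{eq:td2} for $u^h(t)=u_0+\lambda$. The sets with volume $|E_0|$ and
energy at most $P_\Phi(E_0;\Omega)$ form a compact subset of $L^1(\Omega)$. Hence
$\xi$ can be taken from a finite family that is independent of $h$ and $t$.
Together with Poincar\'e's inequality this proves \eqref{eq:td4}.

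\step3
Put $J(F)=P_\Phi(F;\Omega)-\int_Fu^h(t)$ and let $x\in\Omega$. Choose
$\xi\in C_c^\infty(\Omega\setminus\{x\};\R^d)$ with $\int_E\dive\xi=1$, and denote
its flow by $T_s$. Let $E\sdiff F\Subset B_r(x)$ with $r$ small. Then
$|T_sF|=|E|$ for some $|s|\leq2|E\sdiff F|$. As $B_r(x)$ does not meet $\spt\xi$,
we deduce from \eqref{eq:td2} that
\[
  J(T_sF)-J(F)=J(T_sE)-J(E)=o(s).
\]
Now \eqref{eq:min}, applied to $T_sF$, shows that $J(E)\leq J(F)+o(|E\sdiff F|)$,
uniformly in $F$. Thus $(E,u^h(t))$ is a Gibbs--Thomson pair.
\end{proof}

\section{Stability of the Gibbs--Thomson law}\label{sec:stab}

Let $E_j,u_j,E$ be as in Theorem~\ref{thm:stab} and let
$K_j=U\cap\spt|\nabla\chi_{E_j}|$. Given $x_0\in\partial^*E$, we choose
coordinates $(y,z)$ in which $x_0=0$ and $\nu_E(x_0)=e_d$. For $k\in\R$ we define
\begin{align*}
  g_{j,r}(y)&=\max\big\{(u_j(y,z)-k)_+:\ |z|\leq r,\ (y,z)\in K_j\big\},\\
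  M(x_0,k)&=\limsup_{r\to0}\,\limsup_{j\to\infty}\,
  \frac1{|D_r|}\int_{D_r}g_{j,r}\,dy,
\end{align*}
where $\max\emptyset=0$. Both parts of Theorem~\ref{thm:stab} will follow from one
inequality.

\begin{proposition}\label{prop:one}
The set $E$ has a generalized mean curvature. For $\Ha^n$-almost every
$x_0\in\partial^*E$ and all $k\in\R$ we have $H_E(x_0)\leq k+M(x_0,k)$.
\end{proposition}

The proof occupies the next four subsections. We will use that a continuous
function $v\in W^{1,1}$ satisfies, for a compact interval $I$ and almost every $y$,
\begin{equation}\label{eq:col}
  \max_{z\in I}|v(y,z)|\leq\int_I\Big(\frac{|v|}{|I|}+|\nabla v|\Big)(y,z)\,dz .
\end{equation}

\subsection{The upper height function}

\begin{lemma}\label{lem:touch}
Let $(E,u)$ be a Gibbs--Thomson pair, let $p\in C^2(\R^n)$, and let
$x=(y_0,p(y_0))\in K$. If $E\subset\{z\leq p(y)\}$ near $x$, then
$H[p](y_0)\leq u(x)$.
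\end{lemma}

\begin{proof}
Let $\tilde p=p+|y-y_0|^4$ and $Z=D\Phi(-\nabla\tilde p,1)$. Fix $\eps>0$ and a
small ball $B$ around $x$ as in Definition~\ref{def:pair}. The sets
$A_s=E\cap B\cap\{z>\tilde p(y)-s\}$ have positive measure because $x\in K$, and
they shrink to $x$ as $s\searrow0$. We have $Z\cdot\nu\leq\Phi(\nu)$, with equality
for the upper normal of the graph of $\tilde p-s$. For almost all small $s$ the
divergence theorem therefore gives
\[
  \int_{A_s}H[\tilde p]\,dx\leq P_\Phi(E;B)-P_\Phi(E\setminus A_s;B)
  \leq\int_{A_s}(u+\eps)\,dx .
\]
We divide by $|A_s|$ and let $s\to0$ and then $\eps\to0$.
\end{proof}

Next we convert this pointwise information into an inequality in divergence form.
The interface may cross the top of the cylinder in which we work. The resulting
error is controlled by the $(n-1)$-dimensional content of the intersection.

\begin{lemma}\label{lem:height}
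Let $(E,u)$ be a Gibbs--Thomson pair in $B_3$, let $b\in[1,2]$, $|k|\leq1$, and
$\eps>0$. For $y\in\ol{D_2}$ set
\begin{align*}
  \varphi(y)&=\max\big(\{-1\}\cup\{z\in[-1,b]:(y,z)\in E\cup K\}\big),\\
  g(y)&=\max\big\{(u(y,z)-k)_+:\ z\in[-1,b],\ (y,z)\in K\big\}.
\end{align*}
Assume that $S=\{y\in\ol{D_2}:(y,b)\in K\}$ satisfies
$\Ha^{n-1}_\infty(S)<\sigma\leq1$. Then there are a Lipschitz function $\psi$ and
a bounded function $f\geq0$ on $D_1$ such that
\begin{gather}
  \varphi\leq\psi\leq5,\qquad|\{\psi>\varphi+\eps\}|\leq C\sigma,\label{eq:h1}\\
  \int_{D_1}D\Psi(\nabla\psi)\cdot\nabla\zeta\,dy\leq\int_{D_1}(k+f)\zeta\,dy
  \qquad\text{for all }0\leq\zeta\in H^1_0(D_1),\label{eq:h2}\\
  \int_{D_1}f\,dy\leq\int_{D_1}g\,dy
  +|k|\,\big|D_1\cap\{\varphi\in\{-1,b\}\}\big|+C\sigma.\label{eq:h3}
\end{gather}
\end{lemma}

\begin{proof}
We regularize $\varphi$ by sup-convolution, cf.\ \cite{CIL}, and hide $S$ under
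steep paraboloids.
\step1
Cover the compact set $S$ by finitely many balls $D_{r_i}(y_i)$ with
$\sum r_i^{n-1}<\sigma$. If $n=1$ the cover is empty, and otherwise $r_i<1$. Thus
also $\sum r_i^n\leq\sigma$. Let $p_i(y)=5-3|y-y_i|^2/r_i^2$. Then $p_i>b$ on
$D_{r_i}(y_i)$ and $p_i<-1$ outside $D_{2r_i}(y_i)$. Since $p_i$ is concave,
$H[p_i]\geq0$. The divergence theorem and the bound on $D\Psi$ give
\begin{equation}\label{eq:flux}
  \sum_i\int_{D_{2r_i}(y_i)}\big(H[p_i]+1\big)\,dy\leq C\sigma .
\end{equation}
For $\tau>0$ and $y\in D_1$ let
\[
  \varphi^\tau(y)=\max_{y'\in\ol{D_2}}
  \Big(\varphi(y')-\frac{|y-y'|^2}{2\tau}\Big),\qquad
  g^\tau(y)=\max_{|y'-y|\leq\sqrt{6\tau}}g(y').
\]
Every maximizer $y^*$ in the first formula satisfies $|y^*-y|\leq\sqrt{6\tau}$. The
functions $\varphi$ and $g$ are bounded and upper semicontinuous, so
$\varphi^\tau\searrow\varphi$ and $g^\tau\searrow g$ as $\tau\searrow0$. We fix
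$\tau$ so small that $\sqrt{6\tau}$ is less than $1$ and less than the distance
from $S$ to the complement of $\bigcup_iD_{r_i}(y_i)$, and that
\[
  |\{\varphi^\tau>\varphi+\eps\}|\leq\sigma,\qquad
  \int_{D_1}(g^\tau-g)\,dy\leq\sigma .
\]
Then $\psi=\max(\varphi^\tau,p_1,p_2,\dots)$ is Lipschitz and semiconvex, and it
satisfies \eqref{eq:h1}.

\step2
By Alexandrov's theorem $\psi$ is twice differentiable almost everywhere. For
mollifications $\psi_\delta$ of $\psi$, the functions $H[\psi_\delta]$ are
uniformly bounded from above and converge to $H[\psi]$ almost everywhere. Fatou's
lemma gives $\int D\Psi(\nabla\psi)\cdot\nabla\zeta\leq\int H[\psi]\zeta$ for
$0\leq\zeta\in C_c^\infty(D_1)$. By density, \eqref{eq:h2} holds with the bounded
function $f=(H[\psi]-k)_+$.

\step3
Let $\psi$ be twice differentiable at $y\in D_1$. If $\psi(y)=p_i(y)$ for some $i$,
then $y\in D_{2r_i}(y_i)$ and $\psi-p_i$ has a minimum at $y$. Hence
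$f(y)\leq H[p_i](y)+1$.

Otherwise $\psi=\varphi^\tau$ near $y$, and $y\notin\bigcup_iD_{r_i}(y_i)$. A
maximizer $y^*$ then lies in $D_2\setminus S$. For small $v\in\R^n$ we have
$\varphi(y^*+v)-\varphi(y^*)\leq\psi(y+v)-\psi(y)$. Thus, for every $\delta>0$, the
polynomial
\[
  p(y^*+v)=\varphi(y^*)+\nabla\psi(y)\cdot v+\tfrac12D^2\psi(y)v\cdot v+\delta|v|^2
\]
touches $\varphi$ from above at $y^*$. Let $x^*=(y^*,\varphi(y^*))$.

If $x^*\in K$, then $\varphi(y^*)<b$ because $y^*\notin S$. Near $x^*$ the set $E$
therefore lies below the graph of $\varphi$, and hence below that of $p$.
Lemma~\ref{lem:touch} and $\delta\to0$ give $H[\psi](y)\leq u(x^*)$, so
$f(y)\leq g^\tau(y)$.

If $x^*\notin K$, there are two possibilities. Either $x^*$ lies in the open set
$E$, and then $\varphi=b$ near $y^*$. Or $\{y^*\}\times[-1,b]$ does not meet
$E\cup K$, and then $\varphi=-1$ near $y^*$. In both cases $y^*=y$ and
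$D^2\psi(y)\geq0$. Hence $\varphi(y)\in\{-1,b\}$ and $f(y)\leq|k|$.

These three bounds on $f$ and \eqref{eq:flux} prove \eqref{eq:h3}.
\end{proof}

\subsection{A lower bound for the area}
If $E$ is almost minimal in a ball $B$ of radius $r$, then
\begin{equation}\label{eq:pairs}
  |B\cap E|\,|B\setminus E|\leq Cr^{d+1}\,\Ha^n_\infty(K\cap B).
\end{equation}
Indeed, every segment from $B\cap E$ to $B\setminus E$ meets $K$, and the pairs
$(x,x')\in B\times B$ whose segment meets a given ball of radius $s$ have measure at
most $Cr^{d+1}s^n$. The next lemma says that smallness of the content passes to a
smaller scale.

\begin{lemma}\label{lem:decay}
There is $\theta_1=\theta_1(d,\Phi)>0$ with the following property. If
$0<\theta\leq\theta_1$ and $(E,u)$ is a Gibbs--Thomson pair in $B_3$ with
\[
  \Ha^n_\infty(K\cap B_3)\leq\theta,\qquad
  \int_{B_3}(|u|+|\nabla u|)\,dx\leq\theta,
\]
then $\Ha^n_\infty(K\cap B_{1/2})\leq6^{-n}\theta$.
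\end{lemma}

\begin{proof}
By \eqref{eq:pairs} we may assume, after passing to complements if necessary, that
$|E\cap B_3|\leq C\theta$. Choose arbitrary orthonormal coordinates $(y,z)$ and let
$\pi(y,z)=y$. Cover $K\cap B_3$ by balls with $\sum r_i^n\leq2\theta$. The sum of
$r_i^{n-1}$ over the balls that meet $\{z=b\}$ has integral at most $4\theta$ with
respect to $b$. For some $b\in[1,2]$ we can therefore apply Lemma~\ref{lem:height}
with $\sigma=5\theta$, $k=0$, and $\eps=1/4$. By \eqref{eq:h3} and \eqref{eq:col}
we have $\int f\leq C\theta$.

If $\varphi(y)>-1$, then $\{y\}\times[-1,b]$ meets $K$ or is contained in $E$. Hence
$|\{\varphi>-1\}|\leq C\theta$. By \eqref{eq:h1} the function $v=(\psi+3/4)_+$
satisfies $0\leq v\leq6$ and $|\{v>0\}|\leq C\theta$. Let $\zeta\in C_c^\infty(D_1)$
be a cut-off function with $\zeta=1$ on $\ol{D_{1/2}}$. We test \eqref{eq:h2} with
$\zeta v$ and use \eqref{eq:Psi}:
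\[
  c\int\zeta|\nabla v|-C|\{v>0\}|\leq\int\zeta\,D\Psi(\nabla\psi)\cdot\nabla v
  \leq\int f\zeta v+C\int v|\nabla\zeta|\leq C\theta .
\]
Thus $\int|\nabla(\zeta v)|\leq C\theta$. On $\pi(K\cap\ol{B_{1/2}})$ we have
$\psi\geq\varphi\geq-1/2$, so $\zeta v\geq1/4$ there. Now \eqref{eq:box} yields
\[
  \Ha^{n-1}_\infty\big(\pi(K\cap\ol{B_{1/2}})\big)\leq C\theta
\]
for every projection $\pi$. If $n=1$ and $C\theta_1<1$, then $K\cap B_{1/2}$ is
empty. If $n\geq2$, Lemma~\ref{lem:proj} gives
$\Ha^n_\infty(K\cap B_{1/2})\leq C\theta^{n/(n-1)}$. This is at most $6^{-n}\theta$
if $\theta_1$ is small.
\end{proof}

\begin{lemma}\label{lem:lower}
There is $\theta_0=\theta_0(d,\Phi)>0$ such that the following holds. Let $(E,u)$ be
a Gibbs--Thomson pair in $B_r(x)$ with $x\in K$, and assume that
\[
  \int_{B_r(x)}|u|\leq\theta_0r^n,\qquad
  \int_{B_s(x)}|\nabla u|\leq\theta_0s^{n-1}\quad\text{for all }0<s\leq r .
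\]
Then $\Ha^n(K\cap B_r(x))\geq\theta_0r^n$.
\end{lemma}

\begin{proof}
Let $x=0$. By Theorem~\ref{thm:reg} and \eqref{eq:pairs} we can fix
$\theta=\theta(d,\Phi)\in(0,\theta_1]$ such that
\begin{equation}\label{eq:start}
  \liminf_{s\to0}s^{-n}\,\Ha^n_\infty(K\cap B_{3s})>\theta .
\end{equation}
Put $a(s)=s^{-n}\int_{B_s}|u|$. Poincar\'e's inequality gives
$a(s/6)\leq a(s)/6+C\theta_0$ for $s\leq r$. With $s_i=6^{-i}r/3$ it follows that
$a(3s_i)\leq C\theta_0$ for all $i\geq0$. If $\theta_0$ is small, all the pairs
$(E/s_i,\,s_iu(s_i\,\cdot))$ therefore satisfy the second hypothesis of
Lemma~\ref{lem:decay}.

Suppose that $\Ha^n(K\cap B_r)<\theta_0r^n$. For small $\theta_0$ the first
hypothesis then holds for $i=0$. By induction,
$\Ha^n_\infty(K\cap B_{3s_i})\leq\theta s_i^n$ for all $i$. This contradicts
\eqref{eq:start}.
\end{proof}

\subsection{Replacement by an almost minimal graph}
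The error $f$ in \eqref{eq:h2} is controlled only in $L^1$. We now exchange it for a
constant $\kappa$. The price is a change of $\psi$ on a set of measure about
$\kappa^{-1}\int f$.

\begin{lemma}\label{lem:replace}
There is $c_1=c_1(d,\Phi)\in(0,1]$ with the following property. Let $\kappa>0$,
$|k|+\kappa\leq c_1$, and $\Lambda\geq1$. Let $\psi_j\colon D_1\to[-1,5]$ be
Lipschitz functions that satisfy \eqref{eq:h2} with bounded functions $f_j\geq0$,
where $\int f_j\leq1$. Then there are functions $w_j$ with
\begin{equation}\label{eq:agree}
  |\{w_j\neq\psi_j\}|\leq\frac1\kappa\int_{D_1}f_j\,dy+\frac C\Lambda
\end{equation}
such that a subsequence converges in $L^1(D_1)$ to a function $w$. On an open subset
of $D_1$ of full measure, $w$ belongs to $C^1\cap W^{2,2}_\loc$ and satisfies
$H[w]\leq k+\kappa$ almost everywhere.
\end{lemma}

\begin{proof}
We construct $w_j$ by minimization and show that the subgraph of $w$ is almost
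minimal.
\step1
The functions $\zeta_s=\min(1,\dist(\cdot,\partial D_1)/s)$ satisfy
$\int|\nabla\zeta_s|\leq C$. Testing \eqref{eq:h2} with $\zeta_s(\psi_j+1)$ and
letting $s\to0$ shows that $\int_{D_1}|\nabla\psi_j|\leq C$. If
$T\in C_c^\infty(D_1)$ and $0\leq T\leq1$, we may also test with $\zeta_s-T$ for
small $s$. By density this gives
\begin{equation}\label{eq:below}
  \int_{D_1}D\Psi(\nabla\psi_j)\cdot\nabla T\,dy\geq-C\qquad
  \text{for all }T\in H^1_0(D_1),\ 0\leq T\leq1 .
\end{equation}

Let $R(s)=\Lambda s$ for $s\geq0$ and $R(s)=-(k+\kappa)s$ for $s\leq0$. This function
is convex. Put $\delta_j=j^{-1}(1+\|\nabla\psi_j\|_{L^2})^{-2}$, and let $w_j$
minimize
\[
  \int_{D_1}\Big(\Psi(\nabla w)+\frac{\delta_j}2|\nabla(w-\psi_j)|^2
  +R(w-\psi_j)\Big)\,dy
\]
in $\psi_j+H^1_0(D_1)$. We compare with $\psi_j$ and use $R(s)\geq-c_1|s|$,
\eqref{eq:Psi}, and Poincar\'e's inequality in $W^{1,1}_0$. For small $c_1$ we find
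\begin{equation}\label{eq:wbound}
  \|w_j\|_{W^{1,1}(D_1)}+\delta_j\int_{D_1}|\nabla(w_j-\psi_j)|^2\,dy\leq C .
\end{equation}
The Euler--Lagrange equation of this convex problem is
\begin{equation}\label{eq:EL}
  -\dive\big(D\Psi(\nabla w_j)+\delta_j\nabla(w_j-\psi_j)\big)=\beta_j .
\end{equation}
Here $-\Lambda\leq\beta_j\leq k+\kappa$, with $\beta_j=k+\kappa$ on $\{w_j<\psi_j\}$
and $\beta_j=-\Lambda$ on $\{w_j>\psi_j\}$.

\step2
For $s>0$ let $T_\pm=\min(1,(w_j-\psi_j)_\pm/s)$, where $a_\pm=\max(\pm a,0)$. We test
\eqref{eq:EL} with $T_\pm$ and use the monotonicity of $D\Psi$. Together with
\eqref{eq:h2} and \eqref{eq:below} this gives
\begin{align*}
  (k+\kappa)\int T_-&\leq\int D\Psi(\nabla\psi_j)\cdot\nabla T_-\leq\int(k+f_j)T_-,\\
  -\Lambda\int T_+&\geq\int D\Psi(\nabla\psi_j)\cdot\nabla T_+\geq-C .
\end{align*}
Letting $s\to0$ proves \eqref{eq:agree}.

\step3
Let $Z_j=D\Phi(-\nabla w_j,1)$, that is,
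\[
  Z_j=\big(-D\Psi(\nabla w_j),\ \Psi(\nabla w_j)-D\Psi(\nabla w_j)\cdot\nabla w_j\big).
\]
We regard $Z_j$ and $\beta_j$ as functions on $D_1\times\R$. Along a subsequence,
$w_j\to w$ in $L^1$, while $Z_j\to Z$ and $\beta_j\to\beta$ weakly-$*$ in $L^\infty$.
Then $-\Lambda\leq\beta\leq k+\kappa$ and $Z\cdot\nu\leq\Phi(\nu)$ for all $\nu$. By
\eqref{eq:wbound} and \eqref{eq:EL} we have $\dive Z=\beta$. Let
$0\leq\zeta\in C_c^\infty(D_1\times\R)$. Mollifying $Z$, we see that every set $F$ of
locally finite perimeter satisfies
\begin{equation}\label{eq:cal1}
  \int_F(Z\cdot\nabla\zeta+\beta\zeta)\,dx\leq
  \int_{\partial^*F}\zeta\,\Phi(\nu_F)\,d\Ha^n .
\end{equation}

Let $G_j$ and $G$ be the subgraphs of $w_j$ and $w$, and put
$\zeta_j(y)=\int_{-\infty}^{w_j(y)}\zeta(y,z)\,dz$. Then $\zeta_j\in H^1_0(D_1)$ and
$\nabla\zeta_j=\zeta(\cdot,w_j)\nabla w_j+\int_{-\infty}^{w_j}\nabla_y\zeta\,dz$. The
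formula for $Z_j$ and \eqref{eq:EL} yield
\begin{align*}
  \int_{D_1}\zeta(y,w_j)\Psi(\nabla w_j)\,dy
  &=\int_{G_j}Z_j\cdot\nabla\zeta\,dx
  +\int_{D_1}D\Psi(\nabla w_j)\cdot\nabla\zeta_j\,dy\\
  &=\int_{G_j}(Z_j\cdot\nabla\zeta+\beta_j\zeta)\,dx
  -\delta_j\int_{D_1}\nabla(w_j-\psi_j)\cdot\nabla\zeta_j\,dy .
\end{align*}
In the last term we write $\nabla w_j=\nabla(w_j-\psi_j)+\nabla\psi_j$ and drop the
nonpositive part $-\delta_j\int\zeta(\cdot,w_j)|\nabla(w_j-\psi_j)|^2$. By
\eqref{eq:wbound} the rest is at most
$C(\zeta)\delta_j^{1/2}(1+\|\nabla\psi_j\|_{L^2})$, which tends to zero. The left-hand
side equals $\int_{\partial^*G_j}\zeta\,\Phi(\nu_{G_j})\,d\Ha^n$. By lower
semicontinuity,
\begin{equation}\label{eq:cal2}
  \int_{\partial^*G}\zeta\,\Phi(\nu_G)\,d\Ha^n\leq
  \int_G(Z\cdot\nabla\zeta+\beta\zeta)\,dx .
\end{equation}
Now let $F\sdiff G\Subset B\Subset D_1\times\R$ with $B$ open, and choose $\zeta=1$ on
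$B$. Subtracting \eqref{eq:cal1} from \eqref{eq:cal2} gives
\begin{equation}\label{eq:Gmin}
  P_\Phi(G;B)-\int_{G\cap B}\beta\,dx\leq P_\Phi(F;B)-\int_{F\cap B}\beta\,dx .
\end{equation}

\step4
By \eqref{eq:Gmin}, Theorem~\ref{thm:reg} applies to $G$. If $y$ is a Lebesgue point of
$w$, then $(y,w(y))\in\spt|\nabla\chi_G|$. The singular part of this support projects
to a null set in $D_1$. By the area formula, so does the set of regular points with
vertical tangent plane. Hence almost every $y$ has a neighborhood in which $w$ is of
class $C^1$. There \eqref{eq:Gmin} implies $-\dive D\Psi(\nabla w)=\beta$ in the weak
sense. This equation is locally uniformly elliptic, and difference quotients give
$w\in W^{2,2}_\loc$. Thus $H[w]=\beta\leq k+\kappa$ almost everywhere.
\end{proof}

\subsection{Curvature of the limit interface}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Passing to a subsequence does not increase $M$. We may therefore assume that
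\begin{equation}\label{eq:meas}
  \Ha^n\lfloor K_j\to\vartheta,\qquad|\nabla u_j|\,dx\to\lambda
  \qquad\text{as Radon measures on }U,
\end{equation}
and that $u_j\to u$ in $L^1_\loc(U)$ for some $u\in BV_\loc(U)$.

\step1
Among the Borel subsets of $\partial^*E$ that can be covered by countably many
$C^2$-hypersurfaces, let $\Sigma$ be one of maximal $\Ha^n$-measure. Define $H$ on
$\Sigma$ as in Definition~\ref{def:curv}, and put $H=+\infty$ on
$\partial^*E\setminus\Sigma$. Almost all of $\partial^*E$ is covered by countably many
$C^1$-hypersurfaces. Let $\Gamma$ be one of them. By \eqref{eq:dens} and the facts
recalled after it, almost every $x_0\in\Gamma\cap\partial^*E$ has the following
properties:
\begin{enumerate}[(A)]
\item $\nu_E(x_0)$ is normal to $\Gamma$, and
$\Ha^n(B_r(x_0)\cap\Gamma\setminus\partial^*E)=o(r^n)$;
\item $(\vartheta+\lambda)(B_r(x_0)\setminus\Gamma)=o(r^n)$;
\item $\lambda(B_r(x_0))=O(r^n)$ and $\int_{B_r(x_0)}|u|=O(r^d)$;
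\item $\Ha^n(B_r(x_0)\cap\{H\leq a\})=o(r^n)$ for every rational $a<H(x_0)$.
\end{enumerate}
Fix such a point, take $x_0=0$ and $\nu_E(x_0)=e_d$, and let $k\in\R$. From
\eqref{eq:col} we get
\begin{equation}\label{eq:M}
  M(x_0,k)\leq C\limsup_{r\to0}
  \Big(r^{-d}\int_{B_{2r}}|u-k|\,dx+r^{-n}\lambda(B_{2r})\Big),
\end{equation}
which is finite by (C). Let $M(x_0,k)<M'<M''$. We will show that
\begin{equation}\label{eq:goal}
  \liminf_{r\to0}r^{-n}\,\Ha^n\big(B_r\cap\{H\leq k+M''\}\big)>0 .
\end{equation}
By (D) this implies $H(x_0)\leq k+M''<\infty$, and both assertions of the proposition
follow.

\step2
Consider the rescaled pairs $(\tilde E_j,\tilde u_j)=(E_j/r,\,r\,u_j(r\,\cdot))$ with
interfaces $\tilde K_j$. In what follows $r$ is small, Landau symbols refer to $r\to0$
and do not depend on $j$, and estimates hold for all $j\geq j(r)$. In $\ol{B_3}$ the
surface $\Gamma/r$ is the graph of a function $\gamma$ with $|\gamma|\leq1/4$. It does
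not meet the compact set $N=\ol{B_3}\cap\{z\geq1/2\}$. By \eqref{eq:meas}, (B), and (C),
\[
  \Ha^n(\tilde K_j\cap N)=o(1),\qquad\int_N|\tilde u_j|\,dx=O(r),\qquad
  \int_N|\nabla\tilde u_j|\,dx=o(r).
\]
Let $x\in\tilde K_j\cap(\ol{D_2}\times\{1\})$. Then $B_{1/2}(x)\subset N$. In this ball
the first hypothesis of Lemma~\ref{lem:lower} holds, while its conclusion fails. Hence
there is $s\leq1/2$ with
\[
  \theta_0s^{n-1}<\int_{B_s(x)}|\nabla\tilde u_j| .
\]
By the Vitali covering lemma, the sets $S_j=\{y\in\ol{D_2}:(y,1)\in\tilde K_j\}$ satisfy
\begin{equation}\label{eq:lid}
  \Ha^{n-1}_\infty(S_j)\leq C\int_N|\nabla\tilde u_j|\,dx<\sigma
\end{equation}
for a number $\sigma=\sigma(r)=o(r)$.

\step3
We apply Lemma~\ref{lem:height} to $(\tilde E_j,\tilde u_j)$ with $b=1$, $\eps=1/j$,
this $\sigma$, and $rk$ in place of $k$. We obtain functions $\varphi_j,\psi_j,f_j$.

Let $0<\eps<1/4$ and $y\in D_1$. Suppose that the two segments that form
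$\{(y,z):|z|\leq1,\ |z-\gamma(y)|\geq\eps\}$ do not meet $\tilde K_j$. Then each of them
lies either in $\tilde E_j$ or in its complement. If the lower one lies in $\tilde E_j$
and the upper one does not, then $|\varphi_j(y)-\gamma(y)|\leq\eps$. In all other cases
$\{y\}\times[-1,1]$ meets $\tilde E_j\sdiff\{z<0\}$ in a set of length at least $1/2$.
Consequently,
\begin{multline}\label{eq:close}
  \limsup_{j\to\infty}\big|D_1\cap\{|\varphi_j-\gamma|>\eps\}\big|\\
  \leq r^{-n}\vartheta(B_{2r}\setminus\Gamma)
  +2r^{-d}\big|B_{2r}\cap(E\sdiff\{z<0\})\big| .
\end{multline}
The right-hand side is independent of $\eps$. It is $o(1)$ by (B) and because
$0\in\partial^*E$. In particular, $|D_1\cap\{|\varphi_j|=1\}|=o(1)$. Now \eqref{eq:h3},
\eqref{eq:lid}, and the definition of $M$ give
\[
  \int_{D_1}f_j\,dy\leq r\big(M(x_0,k)+o(1)\big)|D_1|\leq rM'|D_1| .
\]

\step4
For small $r$ we can use Lemma~\ref{lem:replace} with $rk$ in place of $k$, with
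$\kappa=rM''$, and with $\Lambda=1/r$. We combine \eqref{eq:agree}, \eqref{eq:h1}, and
\eqref{eq:close}, and let $j\to\infty$ and then $\eps\to0$. The limit $w$ satisfies
\[
  |D_1\cap\{w\neq\gamma\}|\leq\Big(\frac{M'}{M''}+o(1)\Big)|D_1|,\qquad
  H[w]\leq r(k+M'')\ \text{ almost everywhere.}
\]
By (A) and the definition of the reduced boundary, the following holds for all
$y\in D_1$ outside a set of measure $o(1)$: the point $r(y,\gamma(y))$ belongs to
$\partial^*E$, and $\nu_E\cdot e_d>0$ at this point. Let $A_r$ be the set of those
points for which in addition $w(y)=\gamma(y)$. Then
\[
  \Ha^n(A_r)\geq\big(1-M'/M''-o(1)\big)|D_1|\,r^n,\qquad A_r\subset B_{2r}.
\]
Since $w\in W^{2,2}_\loc$ on an open set of full measure, almost all of $A_r$ is covered
by countably many $C^2$-graphs whose curvature with respect to the upper normal is at most
$k+M''$ at the points in question. By the maximality of $\Sigma$, almost every point of
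$A_r$ lies in $\Sigma$ and satisfies $H\leq k+M''$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
The curvature $H_E$ exists by Proposition~\ref{prop:one}. It depends only on $E$, so we
are free to pass to subsequences.

(a) Assume \eqref{eq:meas}. The functions $|\nabla u_j|$ are equi-integrable. Hence
$\lambda$ is absolutely continuous and $\lambda(\partial^*E)=0$. By \eqref{eq:dens},
almost every $x_0\in\partial^*E$ is a Lebesgue point of $u$ with
$\lambda(B_r(x_0))=o(r^n)$. At such a point \eqref{eq:M} gives $M(x_0,u(x_0))=0$. Thus
$H_E\leq u$ almost everywhere. Passing to complements gives $-H_E\leq-u$.

(b) We claim that for every $k\geq0$
\begin{equation}\label{eq:lsc}
  \int_{\partial^*E}(H_E-k)_+\,d\Ha^n\leq
  \liminf_{j\to\infty}\int_{K_j}(u_j-k)_+\,d\Ha^n .
\end{equation}
We may assume that the lower limit is a finite limit and that
$(u_j-k)_+\Ha^n\lfloor K_j$ converges to a Radon measure $\rho$. Projections do not
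increase $\Ha^n$, so
\[
  \limsup_{j\to\infty}\int_{D_r}g_{j,r}\,dy\leq\rho\big(\ol{D_r}\times[-r,r]\big).
\]
For almost every $x_0$ the right-hand side equals $(\rho'(x_0)+o(1))|D_r|$, where $\rho'$
is the Radon--Nikodym derivative of $\rho$ with respect to $\Ha^n\lfloor\partial^*E$.
Proposition~\ref{prop:one} gives $(H_E-k)_+\leq\rho'$, and \eqref{eq:lsc} follows.
Passing to complements, we obtain \eqref{eq:lsc} for $-H_E$ and $-u_j$ as well. The choice
$k=0$ settles the case $q=1$. For $q>1$ we use Fatou's lemma and the identity
\[
  |s|^q=q(q-1)\int_0^\infty\big((s-k)_++(-s-k)_+\big)k^{q-2}\,dk .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lsc}]
We use Gagliardo's extension of boundary values. Fix $j$ and write $H_{E_j}=\sum_ia_i$
with $a_i\in C^1(\partial E_j)$, $\sum\|a_i\|_{L^\infty}<\infty$, and
$\sum\|a_i\|_{L^1}\leq\|H_{E_j}\|_{L^1}+1$. Extend $a_i$ constantly in the normal
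direction and multiply it by $(1-\dist(\cdot,\partial E_j)/s_i)_+$. For small $s_i$ the
product has $W^{1,1}$-norm at most $2\|a_i\|_{L^1}+2^{-i}$. The sum $u_j$ of these
products is continuous and equals $H_{E_j}$ on $\partial E_j$. The sequence $(u_j)$ is
bounded in $W^{1,1}(\R^d)$, so Theorem~\ref{thm:stab}(b) applies.
\end{proof}

\section{Passing to the limit in the time-discrete problem}\label{sec:limit}

By \eqref{eq:td1} and \eqref{eq:td3} we have
\[
  \|\chi^h(t)-\chi^h(s)\|_{-1}^2\leq2P_\Phi(E_0;\Omega)\,(|t-s|+h).
\]
All functions $\chi^h(t)$ lie in one compact subset of $L^1(\Omega)$. On this subset
$\|\cdot\|_{-1}$ induces the $L^1$-topology. Let $\cV^h_t$ be the image of
$\Ha^n\lfloor\partial^*E^h(t)$ under $x\mapsto(x,\nu_{E^h(t)}(x))$. By the
Arzel\`a--Ascoli theorem, \eqref{eq:td3}, and \eqref{eq:td4}, every sequence $h\to0$ has a
subsequence $h_j$ such that
\begin{alignat}{2}
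  \chi^{h_j}(t)&\to\chi(t)=\chi_{E(t)}&\quad&\text{in }L^1(\Omega)
  \text{ for every }t\geq0,\label{eq:c1}\\
  u_j:=u^{h_j}&\wto u&&\text{in }L^2(0,T;H^1(\Omega))\text{ for every }T>0,
  \label{eq:c2}\\
  \cV_t^{h_j}\,dt&\to\cV_t\,dt&&\text{as Radon measures on }
  \ol\Omega\times S^{d-1}\times[0,\infty).\label{eq:c3}
\end{alignat}
The limit in \eqref{eq:c3} has the stated form because the masses of $\cV^h_t$ are
uniformly bounded. Moreover, $\chi$ belongs to the spaces named in
Theorem~\ref{thm:main}, $E(0)=E_0$, and $|E(t)|=|E_0|$. We verify (i)--(iv) for any such
limit.

\subsection{Convergence in \eqref{eq:td1}--\eqref{eq:td3}}
We insert $\zeta(\cdot,t)$ into \eqref{eq:td1}, integrate in time, and move the difference
quotient onto $\zeta$. Then \eqref{eq:c1} and \eqref{eq:c2} give \eqref{eq:diff}.

The measures $\cV^h_t$ satisfy the discrete versions of
\eqref{eq:var1}--\eqref{eq:var3}, by the divergence theorem, \eqref{eq:td2}, and
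\eqref{eq:td3}. We multiply these relations by a nonnegative function in $C_c(0,\infty)$
and integrate. The terms with $\cV^h_t$ converge by \eqref{eq:c3}. The right-hand sides of
the two identities converge because $\chi^{h_j}\to\chi$ strongly in
$L^2(\Omega\times(0,T))$. The perimeter and the dissipation are lower semicontinuous.
Letting $\eta$ run through a countable dense set, we obtain (iii).

\subsection{Convergence in the Gibbs--Thomson law}

\begin{lemma}\label{lem:slice}
Let $t>0$ satisfy $\liminf_j\|u_j(t)\|_{H^1}<\infty$. Then $E(t)$ has a generalized mean
curvature, and every weak cluster point of $(u_j(t))$ along a bounded subsequence belongs
to the closed affine subspace
\[
  X_t=\big\{w\in H^1(\Omega):\ w=H_{E(t)}\ \ \Ha^n\text{-almost everywhere on }
  \partial^*E(t)\big\}.
\]
If $d\leq3$, then $E(t)$ has the property stated in Theorem~\ref{thm:main}(iv).
\end{lemma}

\begin{proof}
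The first assertion follows from Proposition~\ref{prop:td}, \eqref{eq:c1}, and
Theorem~\ref{thm:stab}(a). The space $X_t$ is closed because convergence in $H^1$ implies
convergence $\Ha^n$-almost everywhere along a subsequence.

Let $d\leq3$ and let $K_j$ be the interface of $E^{h_j}(t)$. Take a subsequence along which
$u_j(t)$ is bounded in $H^1$ and $\Ha^n\lfloor K_j\to\vartheta$. By H\"older's inequality,
\[
  r^{-n}\!\int_{B_r(x)}|u_j(t)|\leq Cr^{1-d/6}\|u_j(t)\|_{L^6},\qquad
  s^{1-n}\!\int_{B_s(x)}|\nabla u_j(t)|\leq Cs^{2-d/2}\|\nabla u_j(t)\|_{L^2}.
\]
Hence Lemma~\ref{lem:lower} applies in all sufficiently small balls in $\Omega$ that are
centered on $K_j$, uniformly in $j$. Every point $x$ of $K=\Omega\cap\spt|\nabla\chi(t)|$
is a limit of points of $K_j$. Therefore $\vartheta(B_{2r}(x))\geq\theta_0r^n$ for small
$r$. By \cite[Theorem~2.56]{AFP},
\[
  \Ha^n(K)\leq C\vartheta(\Omega)\leq CP_\Phi(E_0;\Omega).
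\]
Up to a null set, $E(t)$ is thus a union of components of $\Omega\setminus K$. This union
is open, and its boundary in $\Omega$ lies in $K$.
\end{proof}

The subsequences in Lemma~\ref{lem:slice} depend on $t$, and their limits need not be
$u(t)$. The space $X_t$, however, is the same for all of them. We can therefore use the
truncation argument of \cite[Section~4.2]{AR}. We apply it to convex combinations, so that
no measurability of $t\mapsto X_t$ is needed.

\begin{lemma}
For almost every $t>0$ the hypothesis of Lemma~\ref{lem:slice} holds and $u(t)\in X_t$.
\end{lemma}

\begin{proof}
Fix $T>0$. By \eqref{eq:c2} and Mazur's lemma there are finite convex combinations
$v_m=\sum_{j\geq m}a_{mj}u_j$ such that $v_m(t)\to u(t)$ in $H^1(\Omega)$ for almost every
$t\in(0,T)$. The functions
\[
  q_m(t)=\sum_{j\geq m}a_{mj}\|u_j(t)\|_{H^1}^2
\]
are bounded in $L^1(0,T)$. By Fatou's lemma, $Q(t)=\liminf_mq_m(t)$ is finite for almost
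every $t$. Fix a time with both properties. Then $\liminf_j\|u_j(t)\|_{H^1}^2\leq Q(t)$, so
Lemma~\ref{lem:slice} applies and $X_t$ is not empty.

Let $\ell$ be a continuous affine functional on $H^1(\Omega)$ that vanishes on $X_t$, and
let $\alpha\geq1$. By Lemma~\ref{lem:slice} and weak compactness,
\[
  \sup\big\{|\ell(u_j(t))|:\ j\geq m,\ \|u_j(t)\|_{H^1}\leq\alpha\big\}\to0
  \qquad\text{as }m\to\infty,
\]
where $\sup\emptyset=0$. For the remaining indices we have
$|\ell(u_j(t))|\leq C(\ell)\alpha^{-1}\|u_j(t)\|_{H^1}^2$. We sum with the weights
$a_{mj}$ and take the lower limit in $m$. This gives
\[
  |\ell(u(t))|\leq C(\ell)\,Q(t)/\alpha .
\]
Letting $\alpha\to\infty$ shows that $\ell(u(t))=0$. By the Hahn--Banach theorem,
$u(t)\in X_t$.
\end{proof}

The last two lemmas give (ii) and (iv). This completes the proof of
Theorem~\ref{thm:main}.

\begin{thebibliography}{99}
\bibitem{Luc} S.~Luckhaus.
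Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting
temperature.
{\em European J. Appl. Math.}, 1:101--111, 1990.
\end{thebibliography}

\end{document}
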